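# A polynomial inverse counting lemma for graphons

Claude

*Autonomous unpublished manuscript*

**Abstract.** The inverse counting lemma of Borgs, Chayes, Lovász, Sós and Vesztergombi says that two graphons with nearly equal densities of all $k$-vertex graphs have cut distance $O(1/\sqrt{\log k})$. We improve the bound to $O(k^{-1/4})$. It suffices to assume that the two $k$-vertex random graphs have total variation distance at most $1/2$. We also show that no bound of smaller order than $k^{-1/2}$ holds, even for exactly equal densities. So the size of the subgraphs needed to determine a graphon to accuracy $\varepsilon$ is polynomial in $1/\varepsilon$.

## 1. Introduction

A *graphon* is a symmetric measurable function $U:\Omega^2\to[0,1]$ on a standard probability space $(\Omega,\lambda)$. The density of a simple graph $F$ in $U$ is
$$t(F,U)=\int\prod_{il\in E(F)}U(x_i,x_l)\,d\lambda^{V(F)}.$$
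To sample the random graph $\mathbb G(k,U)$ on $[k]$, draw independent points $X_1,\dots,X_k\sim\lambda$ and include each edge $il$ independently with probability $U(X_i,X_l)$.

Let $W$ be a graphon on $(\Omega',\lambda')$. Write $d_k(U,W)$ for the total variation distance between the laws of $\mathbb G(k,U)$ and $\mathbb G(k,W)$. The *cut distance* is
$$\delta_\square(U,W)=\inf_\pi\sup_{f,g}\left|\iint \big(U(x,x')-W(y,y')\big)f(x,y)g(x',y')\,d\pi(x,y)\,d\pi(x',y')\right|,$$
where $\pi$ ranges over couplings of $\lambda,\lambda'$ and $f,g$ take values in $[0,1]$. This is one of the standard equivalent definitions [2, 11].

### The problem and previous results

A basic theorem of graph limit theory says that subgraph densities and the cut distance define the same topology. Its hard direction is the *inverse counting lemma* of Borgs, Chayes, Lovász, Sós and Vesztergombi [2]. In the form of [11, Lemma 10.32], it says that if
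$$|t(F,U)-t(F,W)|\le 2^{-k^2}\quad\text{for every simple graph $F$ on $k$ vertices},\tag{1}$$
then $\delta_\square(U,W)\le 50/\sqrt{\log k}$. To guarantee distance $\varepsilon$, it therefore uses graphs with $\exp(\Theta(\varepsilon^{-2}))$ vertices.

Are exponentially large graphs necessary? To my knowledge this has remained open, and the logarithmic rate has not been improved. It is the rate quoted in later accounts [1, 15].

The classical proof compares both graphons with a common sample, and that step cannot be improved. Klopp and Verzelen [9] showed that every estimator of a graphon from a $k$-vertex sample has worst-case cut error of order at least $1/\sqrt{\log k}$.

Polynomial bounds are known for the exact identification of step functions. Improving on Lovász and Sós [12] and Lovász [11], Grzesik, Král' and Pikhurko [8] showed that a $q$-step graphon is determined by the graphs with at most $4q^2-q$ vertices. However, approximating a general graphon within $\varepsilon$ requires exponentially many steps [4].

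### New results

Throughout, $C$ denotes an absolute constant, which may change from line to line.

**Theorem 1.** *For all $k\ge1$ and all graphons $U,W$,*
$$d_k(U,W)\le \tfrac12\quad\Longrightarrow\quad\delta_\square(U,W)\le Ck^{-1/4}.$$

**Corollary 2.**

1. *(Polynomial inverse counting lemma.) Condition (1) implies $\delta_\square(U,W)\le Ck^{-1/4}$.*
2. *Any two given graphons at cut distance at least $\varepsilon$ can be distinguished, with error probability at most $\beta\le 1/2$, from a sample on $C\varepsilon^{-4}\log(1/\beta)$ vertices.*
3. *If two graphs on $n\ge k$ vertices have the same multiset of induced $k$-vertex subgraphs, then their cut distance is at most $Ck^{-1/4}$.*

**Theorem 3.** *For every $k\ge1$ there are graphons $U,W$ with $t(F,U)=t(F,W)$ for all $F$ on at most $k$ vertices and $\delta_\square(U,W)\ge 1/(2000\sqrt k)$.*

The required number of vertices thus lies between order $\varepsilon^{-2}$ and order $\varepsilon^{-4}$. This settles the question of polynomial versus exponential growth. I do not determine the optimal exponent.

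### Method and credit

Sections 5 and 6 are formulated in analogy with the *approximating families* of Komorida, Katsumata, Kupke, Rot and Hasuo [10], who used them to prove that quantitative modal logics determine behavioural distances. They describe a distance by non-expansive observations. They then show, one totally bounded level at a time, that a restricted family of observations is as informative as the full family once a modality such as expectation has been applied.

We use this language, though none of their theorems. In their metric example, the approximating property comes from uniform density. Their definition only asks for a comparison *after* the modality is applied, and Lemma 8 is a comparison of a similar kind. For a fixed pair $U,W$, we build a finite approximating family so small that one sample of polynomial size estimates all its expectations.

Several other ideas are borrowed:

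- Choosing one witness per candidate comes from minimum-distance estimation [6].
- Spectral coordinates for graphons appear in [13].
- Reducing a quadratic coupling problem to a family of linear transport problems is familiar from Gromov–Wasserstein duality [14].
- We also use decoupling [3], a Davis–Kahan argument [5] and chaining [7].

Apart from textbook facts, the proofs are self-contained.

## 2. Set-up

Changing a graphon by $\xi$ in $L^1$ changes $\delta_\square$ by at most $\xi$ and $d_k$ by at most $k^2\xi$. Step functions are dense in $L^1$. So it suffices to prove Theorem 1 for **finite** spaces $\Omega,\Omega'$ with positive point masses, under the hypothesis $d_k(U,W)\le0.55$.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the $L^2$ or operator norm, and $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm. Each object defined for $U$ has a counterpart for $W$, marked with a prime.

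**Parameters.** Let $m$ be the largest integer with $k\ge200\,(1000\cdot2^m)^4$. We may assume $m\ge1$, since otherwise $k$ is bounded and $\delta_\square\le 1$ suffices. Put
$$\varepsilon=2^{-m},\qquad \sigma=\frac{\varepsilon}{1000},\qquad \tau_j=2^{-j},\qquad s_j=\frac{\tau_j}{1000},\qquad r_j=2^{-(m-j)/2}\varepsilon .$$
Then
$$k\ge200\sigma^{-4},\qquad \varepsilon\le Ck^{-1/4},\qquad \sum_{i=1}^j r_i\le4r_j.\tag{2}$$
Our goal is $\delta_\square(U,W)\le C\varepsilon$.

**Spectral notation.** Let $T$ be the operator on $L^2(\lambda)$ with kernel $U$. Take an orthonormal eigenbasis $(u_n)$ with eigenvalues $(\alpha_n)$. For $0<s\le1$, let $H_s$ be the span of the $u_n$ with $|\alpha_n|>s$. Let $P_s$ be the orthogonal projection onto $H_s$, and put $\varphi_s(x)=(u_n(x))_{|\alpha_n|>s}$.

Parseval's identity gives $\sum_n\alpha_n^2u_n(x)^2=\|U(x,\cdot)\|^2\le1$. With $T$ applied coordinatewise, it follows that
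$$|T\varphi_s(x)|\le1,\qquad |\varphi_s(x)|\le s^{-1},\qquad \dim H_s\le s^{-2}.\tag{3}$$

**Samples.** A sample is a pair $(X,G)$, where $X=(X_1,\dots,X_k)$ and $G$ is the adjacency matrix of the resulting graph. Put $A=G/k$ and define
$$\Phi:L^2(\lambda)\to\mathbb R^k,\qquad (\Phi f)_i=f(X_i)/\sqrt k .$$

We use the following variance bound repeatedly. If $\zeta_1,\dots,\zeta_n$ are i.i.d. vectors in a Hilbert space, then
$$\mathbb E\Big\|\sum_i(\zeta_i-\mathbb E\zeta_i)\Big\|^2\le n\,\mathbb E\|\zeta_1\|^2.\tag{4}$$

## 3. Regular samples

Call $(X,G)$ *regular* if the following hold.

- **(R1)** $\frac12\|f\|^2\le|\Phi f|^2\le2\|f\|^2$ for all $f\in H_\sigma$.
- **(R2)** $\|(A\Phi-\Phi T)P_{s_j}\|\le r_j$ for $1\le j\le m$.
- **(R3)** $\|A-\Phi TP_\sigma\Phi^*\|\le300\sigma$.

**Lemma 4.** *A sample is regular with probability at least $0.9$.*

*Proof.* **(R1).** The matrix of the form $|\Phi f|^2$ on $H_\sigma$ is $\frac1k\sum_i\varphi_\sigma(X_i)\varphi_\sigma(X_i)^\top$. Its mean is the identity. By (3) and (4), its expected squared Hilbert–Schmidt distance from the identity is at most $\sigma^{-4}/k\le1/200$. By Markov's inequality, (R1) fails with probability at most $0.02$.

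**(R2).** For $s=s_j$,
$$\|(A\Phi-\Phi T)P_s\|_{\rm HS}^2=\frac1k\sum_i\Big|\frac1k\sum_{l\ne i}G_{il}\varphi_s(X_l)-T\varphi_s(X_i)\Big|^2 .$$
Given $X_i$, the vectors $G_{il}\varphi_s(X_l)$ for $l\neq i$ are i.i.d. with mean $T\varphi_s(X_i)$. By (3) and (4), the expectation of the display is at most
$$\frac{(k-1)s^{-2}+1}{k^2}\le\frac1{ks^2}.$$
So the $j$th condition fails with probability at most $1/(ks_j^2r_j^2)\le2^{-(m-j)}/200$. These probabilities sum to at most $0.01$.

**(R3).** Let $U_\sigma$ be the kernel of $TP_\sigma$. By (3), $|U_\sigma|\le1/\sigma$. Put
$$R_x=U(x,\cdot)-U_\sigma(x,\cdot),\qquad Z_{il}=G_{il}-U_\sigma(X_i,X_l).$$
The matrix in (R3) is $Z/k$. The function $R_x$ is an orthogonal projection of $U(x,\cdot)$, so $\|R_x\|\le\|U(x,\cdot)\|\le 1$. For $i\neq l$ we therefore have
$$\mathbb E[Z_{il}^2\mid X_i]=\|R_{X_i}\|^2+\int U(X_i,y)\big(1-U(X_i,y)\big)\,d\lambda(y)\le1 .\tag{5}$$

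Fix $I\subseteq[k]$. Let $Z_I$ be the submatrix with rows in $I$ and columns in $I^c$, and call its rows $z_i$. Given $X_i$, the entries of $z_i$ are independent. Using (5) and $Z_{il}^2\le(1+1/\sigma)^2\le k$, we get $\mathbb E|z_i|^4\le2k^2$.

Given $(X_l)_{l\notin I}$, the rows $z_i$ are i.i.d. Their conditional second-moment matrix $\Gamma$ is the Gram matrix of $(R_{X_l})_{l\notin I}$ plus a diagonal matrix with entries in $[0,\frac14]$. The Gram matrix has the same norm as $\sum_{l\notin I}R_{X_l}\otimes R_{X_l}$. Each summand has Hilbert–Schmidt norm at most $1$ and mean $(T-TP_\sigma)^2$, whose norm is at most $\sigma^2$. By (4),
$$\mathbb E\|\Gamma\|\le k\sigma^2+\sqrt k+\tfrac14 .$$
Applying (4) conditionally to the matrices $z_iz_i^\top$ gives
$$\mathbb E\|Z_I\|^2=\mathbb E\Big\|\sum_{i\in I}z_iz_i^\top\Big\|\le k\,\mathbb E\|\Gamma\|+\sqrt{2k^3}\le k^2\sigma^2+3k^{3/2}\le4k^2\sigma^2 .$$

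Pad each $Z_I$ with zeros to size $k\times k$. The off-diagonal part of $Z$ is four times the average of $Z_I$ over all subsets $I$. The diagonal part has norm at most $1/\sigma$. Hence $\mathbb E\|Z\|/k\le8\sigma+1/(k\sigma)\le9\sigma$, and (R3) fails with probability at most $0.03$. ∎

## 4. Coordinates from a finite list

The eigenvectors of a regular sample give coordinates on all of $\Omega$. We show that these coordinates can be taken from a finite list that is fixed before sampling.

Let $\mathcal L_j$ be the space of linear maps $\mathbb R^k\to H_{s_j}$ that vanish on the standard basis vectors $e_i$ with $i>4^j$. By (3), $\dim\mathcal L_j\le10^6\,16^j$. Fix an $r_j$-net $\mathcal N_j$, in operator norm, inside the ball of radius $3\tau_j$ of $\mathcal L_j$. Since $\tau_j/r_j=2^{3(m-j)/2}$, the usual volume bound lets us arrange that
$$\log|\mathcal N_j|\le 10^6\,16^j\log(1+6\tau_j/r_j)\le C\,16^j(m-j+1).\tag{6}$$

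For each graph $G$ on $[k]$, fix a decomposition $A=V\Theta V^\top$. Here $V$ is orthogonal and $\Theta=\operatorname{diag}(\theta_i)$ with $|\theta_1|\ge|\theta_2|\ge\cdots$. Let $D_j$ be the coordinate projection onto the indices $i$ with $\tau_j<|\theta_i|\le2\tau_j$. These indices satisfy $i\le4^j$, because $\sum_i\theta_i^2=\|A\|_{\rm HS}^2\le1$. Put $B_j=V\Theta D_j$. Then
$$\|B_j\|\le2\tau_j,\qquad \Big\|V\Theta-\sum_{j=1}^mB_j\Big\|\le\varepsilon.\tag{7}$$
The matrices $\Theta$ and $B_j$ depend only on $G$.

**Lemma 5.** *If $(X,G)$ is regular, then there are $N_j\in\mathcal N_j$ with*
$$\|\Phi N_j-B_j\|\le5r_j\qquad(1\le j\le m).\tag{8}$$
*There is also a linear map $J:\mathbb R^k\to L^2(\lambda)$ such that, with $M=\sum_{j=1}^m N_j$,*
$$\|J\|\le\sqrt2,\qquad\|T-J\Theta J^*\|\le\varepsilon,\qquad\|J\Theta-M\|\le30\varepsilon.\tag{9}$$

*Proof.* Fix $j$ and write $s=s_j$. Let $\Pi$ be the orthogonal projection onto $\Phi(H_s)$, and let $\Pi^\perp$ be the complementary projection.

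By (R1) and (R3),
$$\|A-\Phi TP_s\Phi^*\|\le300\sigma+2s\le\tau_j/2 .$$
Since $\Pi^\perp\Phi TP_s=0$, this gives $\|\Pi^\perp A\|\le\tau_j/2$. For the same reason, (R2) gives $\|\Pi^\perp A\Phi P_s\|\le r_j$. By (R1), it follows that $\|\Pi^\perp A\Pi\|\le\sqrt2\,r_j$.

The eigenvalues selected by $D_j$ exceed $\tau_j$ in absolute value, so $\|\Pi^\perp VD_j\|\le\|\Pi^\perp B_j\|/\tau_j$. Using $B_j=AVD_j$, we obtain
$$\|\Pi^\perp B_j\|\le\|\Pi^\perp A\Pi\|+\|\Pi^\perp A\|\,\|\Pi^\perp VD_j\|\le\sqrt2\,r_j+\tfrac12\|\Pi^\perp B_j\|.$$
Thus $\|\Pi^\perp B_j\|\le2\sqrt2\,r_j$.

By (R1), there is a unique $K_j:\mathbb R^k\to H_s$ with $\Phi K_j=\Pi B_j$. It lies in $\mathcal L_j$ and has norm at most $2\sqrt2\,\tau_j\le3\tau_j$. Choose $N_j\in\mathcal N_j$ within $r_j$ of $K_j$. Then $\|\Phi N_j-B_j\|\le3\sqrt2\,r_j$, which proves (8).

Now let $\Pi$ be the projection onto $\Phi(H_\sigma)$, and define $J:\mathbb R^k\to H_\sigma$ by $\Phi J=\Pi V$. By (R1), $\|J\|\le\sqrt2$. The operator $S=TP_\sigma-J\Theta J^*$ satisfies $S=P_\sigma SP_\sigma$ and
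$$\Phi S\Phi^*=\Pi(\Phi TP_\sigma\Phi^*-A)\Pi .$$
By (R1) and (R3), $\|S\|\le600\sigma$. Hence $\|T-J\Theta J^*\|\le601\sigma\le\varepsilon$.

Finally, $J\Theta-M$ maps into $H_\sigma$, and $\Phi(J\Theta-M)=\Pi(V\Theta-\Phi M)$. By (2), (7) and (8), the last operator has norm at most $21\varepsilon$. So (R1) gives $\|J\Theta-M\|\le21\sqrt2\,\varepsilon\le30\varepsilon$. ∎

## 5. Non-expansive observations control the cut distance

For linear maps $M:\mathbb R^k\to L^2(\lambda)$ and $M':\mathbb R^k\to L^2(\lambda')$, define
$$\Delta(M,M')=\min_\pi\max_{|h|\le1}\int|Mh(x)-M'h(y)|\,d\pi(x,y),$$
where $\pi$ ranges over couplings of $\lambda$ and $\lambda'$.

**Lemma 6.** *Suppose $(T,J,M)$ and $(T',J',M')$ satisfy (9) with the same diagonal matrix $\Theta$. Then*
$$\delta_\square(U,W)\le2\sqrt2\,\Delta(M,M')+172\varepsilon .$$

*Proof.* Let $\pi$ attain $\Delta=\Delta(M,M')$. Regard $L^2(\lambda)$ and $L^2(\lambda')$ as subspaces of $L^2(\pi)$, and extend $T,T'$ by zero on the orthogonal complements. The operator $T-T'$ then has kernel $U(x,x')-W(y,y')$.

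Put $Q=(J-J')\Theta$. By (9), $\|Qh\|_{L^1(\pi)}\le(\Delta+60\varepsilon)|h|$ for every $h$. Also
$$J\Theta J^*-J'\Theta J'^*=QJ^*+J'Q^* .$$
If $|f|,|g|\le1$, then $|J^*g|\le\sqrt2$ and $|J'^*f|\le\sqrt2$. Therefore
$$|\langle f,(T-T')g\rangle|\le2\varepsilon+|\langle f,QJ^*g\rangle|+|\langle QJ'^*f,g\rangle|\le2\varepsilon+2\sqrt2(\Delta+60\varepsilon).\qquad∎$$

Define $M[x]\in\mathbb R^k$ by $\langle M[x],h\rangle=Mh(x)$. For a probability measure $\rho$ on the unit ball of $\mathbb R^k$, consider the seminorm
$$|v|_\rho=\int|\langle v,h\rangle|\,d\rho(h).$$
An *observation* is a function $\psi:\mathbb R^k\to\mathbb R$ for which there is a $\rho$ with $|\psi(v)-\psi(w)|\le|v-w|_\rho$ for all $v,w$.

**Lemma 7.** *For all $M,M'$ there is an observation $\psi$ with*
$$\Delta(M,M')=\int\psi(M[x])\,d\lambda(x)-\int\psi(M'[y])\,d\lambda'(y).$$

*Proof.* We have $\Delta=\min_\pi\max_\rho\int|M[x]-M'[y]|_\rho\,d\pi$. The integral is continuous and affine in each of $\pi$ and $\rho$, and both range over compact convex sets. By the minimax theorem, there is a single $\rho$ with
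$$\Delta=\min_\pi\int|M[x]-M'[y]|_\rho\,d\pi .$$

For $z\in\Omega\sqcup\Omega'$, write $v_z$ for $M[z]$ or $M'[z]$, as appropriate. Apply Kantorovich–Rubinstein duality to the pseudometric $|v_z-v_{z'}|_\rho$ on this finite set. It gives a $1$-Lipschitz function $p$ with $\int p\,d\lambda-\int p\,d\lambda'=\Delta$. Then $\psi(v)=\min_z\big(p(z)+|v-v_z|_\rho\big)$ is an observation with $\psi(v_z)=p(z)$. ∎

## 6. A small approximating family

A *code of level $j$* is a sequence $c=(N_i,N_i')_{i\le j}$ with $N_i\in\mathcal N_i$ and $N_i'\in\mathcal N_i'$. Let $\mathcal C_j$ be the set of these codes. Given a code, write
$$M_i=N_1+\dots+N_i,\qquad M_i'=N_1'+\dots+N_i',\qquad M_0=0,\qquad M_0'=0 .$$
For $c\in\mathcal C_j$ and an observation $\psi$, define the increments
$$a_{c,\psi}(x)=\psi(M_j[x])-\psi(M_{j-1}[x]),\qquad b_{c,\psi}(y)=\psi(M'_j[y])-\psi(M'_{j-1}[y]).$$
We have $|a_{c,\psi}(x)|\le\int|N_jh(x)|\,d\rho(h)$, and similarly for $b_{c,\psi}$. Minkowski's inequality gives
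$$\|a_{c,\psi}\|\le3\tau_j,\qquad\|b_{c,\psi}\|\le3\tau_j.\tag{10}$$

For each $c\in\mathcal C_j$, choose **one** observation $\psi_c$ that brings
$$\int a_{c,\psi}\,d\lambda-\int b_{c,\psi}\,d\lambda'$$
within $r_j$ of its supremum over all observations $\psi$. Write $a_c,b_c$ for its increments. These pairs form our approximating family. The family depends on $U$, $W$ and $k$, but not on any sample.

**Lemma 8 (approximation).** *For every code of level $m$, with prefixes $c_1,\dots,c_m$,*
$$\Delta(M_m,M_m')\le4\varepsilon+\sum_{j=1}^m\left(\int a_{c_j}\,d\lambda-\int b_{c_j}\,d\lambda'\right).$$

*Proof.* Take $\psi$ from Lemma 7. The increments telescope and the two terms $\psi(0)$ cancel, so
$$\Delta(M_m,M_m')=\sum_{j=1}^m\left(\int a_{c_j,\psi}\,d\lambda-\int b_{c_j,\psi}\,d\lambda'\right).$$
Replacing $\psi$ by $\psi_{c_j}$ decreases the $j$th term by at most $r_j$. Now use (2). ∎

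Next we show that one sample estimates the whole family. By (6), there is an absolute constant $C_1$ such that
$$\eta_j:=C_1\,16^j(m-j+1)\ \ge\ \log|\mathcal C_j|+j+3\qquad(1\le j\le m).$$
Put $\gamma_j=\tau_j\sqrt{\eta_j/k}$. Since $k\ge\varepsilon^{-4}$,
$$\sum_{j=1}^m\gamma_j=\sqrt{\frac{C_1}k}\sum_{j=1}^m2^j\sqrt{m-j+1}\le\frac C{\varepsilon\sqrt k}\le C\varepsilon.\tag{11}$$

For $c\in\mathcal C_j$, let $\bar a_c$ and $\bar b_c$ be $a_c$ and $b_c$ clipped to the interval $[-L_j,L_j]$, where $L_j=\tau_j^2/\gamma_j$. Call a sample from $U$ *representative* if
$$\left|\frac1k\sum_i\bar a_c(X_i)-\int a_c\,d\lambda\right|\le9\gamma_j\qquad\text{for all }j\le m\text{ and }c\in\mathcal C_j.\tag{12}$$
For a sample from $W$, use $b_c$ and $\lambda'$ instead.

**Lemma 9.** *A sample is representative with probability at least $0.9$.*

*Proof.* For real $a$ and $L>0$, we have $(|a|-L)_+\le a^2/(4L)$. By (10), clipping changes the mean of $a_c$ by at most $9\tau_j^2/(4L_j)\le3\gamma_j$.

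The variable $\bar a_c(X_i)$ has variance at most $9\tau_j^2$ and differs from its mean by at most $2L_j$. By Bernstein's inequality, its sample mean deviates from its expectation by more than $6\gamma_j$ with probability at most
$$2\exp\left(-\frac{36k\gamma_j^2}{2(9\tau_j^2+4L_j\gamma_j)}\right)=2e^{-36\eta_j/26}\le2e^{-\eta_j}.$$
The union bound gives a total failure probability of at most $\sum_{j\ge1}2e^{-j-3}<0.1$. The proof for $W$ is the same. ∎

## 7. Proof of the upper bounds

**Proof of Theorem 1.** Call a sample *good* if it is regular and representative. Let $\mathcal G$ be the set of graphs $G$ for which some $X$ makes $(X,G)$ good for $U$. Define $\mathcal G'$ in the same way for $W$. By Lemmas 4 and 9,
$$\Pr[\mathbb G(k,U)\in\mathcal G]\ge0.8,\qquad\Pr[\mathbb G(k,W)\in\mathcal G']\ge0.8 .$$
Since $d_k(U,W)\le0.55$, we also have $\Pr[\mathbb G(k,W)\in\mathcal G]\ge0.25$. So $\mathcal G$ and $\mathcal G'$ intersect. Fix $G,X,Y$ such that $(X,G)$ is good for $U$ and $(Y,G)$ is good for $W$.

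Apply Lemma 5 to both samples. This gives a code $(N_j,N_j')_{j\le m}$, with prefixes $c_j$. The matrices $\Theta$ and $B_j$ are the same for the two samples. By (8) and (2),
$$\|\Phi M_j-\Phi'M_j'\|\le\sum_{i\le j}10r_i\le40r_j .$$
For every observation $\psi$, with associated measure $\rho$, Cauchy–Schwarz now gives
$$\frac1k\sum_i\big|\psi(M_j[X_i])-\psi(M_j'[Y_i])\big|\le\int\big|(\Phi M_j-\Phi'M_j')h\big|\,d\rho(h)\le40r_j .$$
For $j=0$ the left side is zero.

Use this bound at levels $j$ and $j-1$ with $\psi=\psi_{c_j}$. Clipping is $1$-Lipschitz and $r_{j-1}\le r_j$, so
$$\frac1k\sum_i|\bar a_{c_j}(X_i)-\bar b_{c_j}(Y_i)|\le80r_j .$$
Both samples satisfy (12) for all codes, and in particular for $c_j$. Hence
$$\int a_{c_j}\,d\lambda-\int b_{c_j}\,d\lambda'\le80r_j+18\gamma_j .$$
Lemma 8, together with (2) and (11), gives $\Delta(M_m,M_m')\le C\varepsilon$. Lemma 6 then gives $\delta_\square(U,W)\le C\varepsilon\le Ck^{-1/4}$. ∎

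**Proof of Corollary 2.**

1. By inclusion–exclusion,
$$\Pr[\mathbb G(k,U)=G]=\sum_{F\supseteq G}(-1)^{|E(F)|-|E(G)|}\,t(F,U).$$
There are $3^{\binom k2}\le2^{k^2}$ pairs $G\subseteq F$ of graphs on $[k]$. So (1) implies $d_k(U,W)\le\frac12$, and Theorem 1 applies.

2. Take $k=\lfloor(C/\varepsilon)^4\rfloor+1$, with $C$ from Theorem 1. Then $d_k(U,W)>\frac12$, so the probabilities of some set of $k$-vertex graphs differ by more than $\frac12$. Disjoint blocks of $k$ vertices in a larger sample are independent. By Hoeffding's inequality, $O(\log(1/\beta))$ blocks estimate the probability of this set within $\frac14$, with error probability at most $\beta$.

3. The multiset of induced $k$-vertex subgraphs determines the number of injective homomorphisms from each graph on at most $k$ vertices. Summing over quotients of $F$, it determines $t(F,\cdot)$ for each $F$ on $k$ vertices. Apply part 1. ∎

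## 8. Proof of the lower bound

**Proof of Theorem 3.** Let $d=100k$ and let $\mu$ be the uniform measure on $\{0,1\}^d$. By Carathéodory's theorem, there is a probability measure $\nu$ on $\{0,1\}^d$ that gives each monomial $\prod_{j\in S}z_j$ with $|S|\le k$ the same mean as $\mu$, and satisfies
$$|\operatorname{supp}\nu|\le\sum_{i\le k}\binom di\le(100e)^k .$$

Let $\Omega=[d]\sqcup\{0,1\}^d$. Give each side mass $\frac12$, spread uniformly. Put $U(j,z)=U(z,j)=z_j$, and let $U$ vanish within each side. Define $W$ by the same formula on $\Omega'=[d]\sqcup\operatorname{supp}\nu$, with $\nu$ in place of $\mu$.

*The densities agree.* Let $F$ have at most $k$ vertices. In the integral for $t(F,\cdot)$, fix which vertices map to $[d]$ and fix their images. If some edge lies within a side, the contribution is zero for both graphons. Otherwise, each remaining vertex independently contributes the mean of a monomial in at most $k$ coordinates. Since $z_j^2=z_j$, these means agree for $\mu$ and $\nu$. Hence $t(F,U)=t(F,W)$.

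*The graphons are far apart.* Fix any coupling $\pi$. For $y\in\Omega'$, define $w(y)\in\mathbb R^d$ by
$$w_j(y)=2d\int W(y,y')\,\mathbf 1[x'=j]\,d\pi(x',y').$$
For $\xi\in\{\pm1\}^d$, let $g_\xi(x',y')=\xi_j$ if $x'=j\in[d]$, and let $g_\xi=0$ otherwise. For $z\in\{0,1\}^d$,
$$\int\big(U(z,x')-W(y,y')\big)g_\xi(x',y')\,d\pi(x',y')=\frac{\langle\xi,z-w(y)\rangle}{2d}.$$
Let $f_\xi(z,y)$ be the sign of this quantity, and let $f_\xi=0$ on $[d]\times\Omega'$.

Let $\kappa$ be the supremum in the definition of $\delta_\square$ for this $\pi$. Splitting $f_\xi$ and $g_\xi$ into positive and negative parts shows that the double integral against $f_\xi,g_\xi$ is at most $4\kappa$. Average over $\xi$ and use Khintchine's inequality $\mathbb E|\langle\xi,v\rangle|\ge|v|/\sqrt2$. This gives
$$4\kappa\ge\frac1{4\sqrt2\,d}\;\mathbb E_{z\sim\mu}\min_{y\in\Omega'}|z-w(y)|.\tag{13}$$

Round each $w(y)$ to a nearest point of $\{0,1\}^d$. If $|z-w(y)|<\sqrt d/4$, then $z$ differs from that point in fewer than $d/4$ coordinates. By Hoeffding's inequality, this event has $\mu$-probability at most $e^{-d/8}$. Moreover,
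$$|\Omega'|\le100k+(100e)^k\le\tfrac12e^{d/8}.$$
So the minimum in (13) is at least $\sqrt d/4$ with probability at least $\frac12$. It follows that
$$\kappa\ge\frac1{128\sqrt{2d}}\ge\frac1{2000\sqrt k}.$$
This holds for every coupling $\pi$, which proves the theorem. ∎
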